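# D-Brane Phases of Calabi–Yau Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a D-brane at any three-dimensional Calabi–Yau singularity whose quiver algebra is a noncommutative crepant resolution. We prove that every projective crepant resolution, with every Kähler class, is a vacuum moduli space of that one gauge theory, and we find all the Fayet–Iliopoulos parameters that produce it. They form $|W|$ disjoint real tori, where $W$ is the Weyl group of the curves of singularities. The dimension of each torus is the number of compact divisors. The parameters are given by a closed formula that is continuous through every flop.

## 1. Introduction

Fundamental strings can pass between Calabi–Yau spaces of different topology [1,2]. For a D-brane probe, space is the moduli space of vacua of a gauge theory, and its shape is controlled by Fayet–Iliopoulos (FI) parameters [3,4]. One would therefore like to know which geometries these parameters reach, and which parameters lead to a given geometry.

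Greene [5] showed that varying the FI parameters produces flops in the resolution of $\mathbb C^3/(\mathbb Z_2\times\mathbb Z_2)$, and Muto [6] studied $\mathbb C^3/\mathbb Z_{11}$. The map from FI parameters to Kähler classes is piecewise linear [7]. Craw and Ishii [8] proved that it reaches every projective crepant resolution of an abelian orbifold. Yamagishi [9] extended this to all finite subgroups of $SL_3(\mathbb C)$, and his argument also gives every Kähler class [10, Lemma 3.2]. All projective crepant resolutions are likewise known to occur for toric singularities [11] and for compound Du Val singularities [12,13]. These proofs cross one wall at a time and use special features of the class at hand. Related work realizes a given quiver algebra by a tilting bundle, on the standard resolution of a del Pezzo cone [14] and in the compound Du Val case [15].

Here we remove the restriction on the type of singularity, and we invert the map. Starting from a resolution and a Kähler class, we build the tautological bundle directly and read off the FI parameters from it. To our knowledge the existence statement is new in this generality, and the determination of all the parameters is new already for nonabelian orbifolds with compact divisors.

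In the toric case, tori are to be expected from the integrability of dimer models [16,17] and its tropical limit [18], through the dictionary in [19]. George [20] has recently tropicalized Fock's inverse spectral map. Our formula reduces in that case to an expression of the same kind, but its derivation needs no spectral curve. The method combines elementary modifications of sheaves, in the spirit of Langton [21] and Chen–Sun [22], with the comparison of hearts that Bridgeland used for K3 surfaces [23].

Section 2 sets up the problem, and section 3 shows the mechanism for $\mathbb C^3/\mathbb Z_3$. Section 4 states the theorem and constructs the FI parameters for a fixed resolution. Section 5 carries the construction through flops and completes the proof. Section 6 contains our conclusions.

## 2. D-branes on Calabi–Yau singularities

Let $R$ be the local ring of a normal Gorenstein complex threefold at a closed point $o$, and let $X=\operatorname{Spec}R$. The gauge theory is encoded in its path algebra modulo the F-terms. We assume that this algebra is a *noncommutative crepant resolution* [24]. That is,
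$$\Lambda=\operatorname{End}_R(M),\qquad M=M_1\oplus\dots\oplus M_n,$$
where $M$ is reflexive and $\Lambda$ is maximal Cohen–Macaulay over $R$ and has finite global dimension. The summands are the nodes of the quiver, in the sense that their projectors $e_i$ form a basis of $\Lambda/\operatorname{rad}\Lambda$. We write $s_i$ for the simple right modules. Orbifolds, consistent dimer models and del Pezzo quivers are all of this form.

A single brane has gauge group $\prod U(d_i)$, with $d_i=\operatorname{rank}M_i$. The $d_i$ have no common factor, as one sees by resolving $\operatorname{Hom}(M,R)$ by sums of the projectives $e_i\Lambda$ and counting ranks. The FI parameters range over
$$\Theta=\{\zeta\in\mathbb R^n:\ \zeta\cdot d=0\}.$$
Solving the D-terms amounts to imposing stability [25]. A module of dimension vector $d$ is semistable if every submodule $N$ has $\zeta\cdot\dim N\ge0$. It is stable if the inequality is strict for proper nonzero $N$.

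Call $\zeta$ *generic* if $\zeta\cdot d'\ne0$ for all integer vectors $0<d'<d$. The generic parameters form finitely many chambers. Call $\zeta$ *very general* if $\zeta\cdot d'\neq0$ for all $d'\in\mathbb Z^n\setminus\mathbb Zd$.

We use two known results.

**(A)** For generic $\zeta$, the moduli space $\mathcal V_\zeta$ of stable modules is a projective crepant resolution of $X$. It carries a universal bundle $V=\bigoplus V_i$, unique up to a line bundle. The dual $P=V^\vee$ satisfies $\operatorname{RHom}(P,P)=\Lambda$, and $\operatorname{RHom}(P,-)$ is a derived equivalence ([26]; [24, Theorem 6.3.1 and Remark 6.6.1]). By the quotient construction, the class
$$\kappa(\zeta)=\sum_i\zeta_i\,c_1(V_i)\tag{2.1}$$
is ample. It is the Kähler class seen by the brane.

**(B)** There are finitely many projective crepant resolutions $\pi:Y\to X$. They are isomorphic in codimension one, so they share a space $N^1$ of real divisor classes. Their nef cones are rational polyhedral and subdivide the movable cone, whose interior we call $\mathcal K$. A class in $\operatorname{Nef}(Y)\cap\mathcal K$ defines a contraction of at most finitely many curves, whose target does not depend on $Y$ [27].

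Thus $\mathcal K$ consists of all the Kähler cones, joined along their flop walls.

Put $Z=\pi^{-1}(o)$ and $U=Y\setminus Z$. The scheme $U$ is the minimal resolution of $X\setminus\{o\}$, so it is the same for all $Y$. Let $D_1,\dots,D_g$ be the compact divisors, that is, the two-dimensional components of $Z$.

Over the smooth locus of $X$, the algebra $\Lambda$ is locally free and hence so is $M$. After a twist we may therefore regard $P$ as a $\Lambda$-invariant subsheaf of $M\otimes\mathbb C(X)$ which equals $M$ over that locus. We always do so. The remaining freedom is a twist by an exceptional divisor.

**The map $\kappa$ is continuous on $\Theta$.** Let $\zeta$ lie in the closures of two chambers. At the generic point of an exceptional divisor $E$, with uniformizer $t$, the two universal bundles give lattices $V,V'$ with $\zeta$-semistable reductions. Since $\zeta\cdot d=0$, we may rescale so that $V\subset V'$.

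The coefficient of $E$ in the difference of the two expressions (2.1) is $\sum\zeta_i\operatorname{length}(V_i'/V_i)$. Now $V'/V$ is filtered by quotients of $V'/tV'$, and also by submodules of $V/tV$. So this coefficient is both $\le0$ and $\ge0$.

**The period matrix.** For $\omega\in\operatorname{Nef}(Y)\cap\mathcal K$, set
$$Q_{ab}(\omega)=-\,\omega\cdot D_a\cdot D_b .\tag{2.2}$$
By (B), $\omega$ is a positive combination of smooth surfaces $H$, each pulled back from a general very ample divisor on the contraction defined by $\omega$. These surfaces miss the contracted curves. Hence $Q(\omega)$ does not depend on $Y$, and it is continuous on $\mathcal K$.

The curves $H\cap D_a$ are nonzero, have no common components, and are contracted by $\pi$. By Mumford's theorem [28], $Q(\omega)$ is positive definite. Its off-diagonal entries are $\le0$, so its inverse has nonnegative entries. There is therefore a divisor
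$$A=\sum_a\alpha_aD_a,\quad \alpha_a\in\mathbb Z_{>0},\qquad\text{with}\quad \omega\cdot A\cdot D_a<0\ \text{ for all }a.\tag{2.3}$$

**The Weyl group.** Along each curve $p$ of singular points, $X$ has a transverse ADE singularity with Weyl group $W_p$. The monodromy, meaning the absolute Galois group of the function field of the curve, acts on the Dynkin diagram. We set
$$W=\prod_pW_p^{\rm mon},$$
the product of the invariant subgroups. For an isolated singularity $W$ is trivial.

## 3. An Example

For $\mathbb C^3/\mathbb Z_3$ the only resolution is the total space of $\mathcal O_{\mathbb P^2}(-3)$, with $D=\mathbb P^2$. There are two FI parameters, but a single Kähler parameter $t$, the area of a line. The bundles $P$ that occur are
$$\mathcal O(k-1)\oplus\mathcal O(k)\oplus\mathcal O(k+1),$$
where $\mathcal O(l)$ belongs to the node $l\bmod3$.

For $k=0$, stability requires $\zeta_{-1}>0>\zeta_1$, and (2.1) gives $t=\zeta_{-1}-\zeta_1$. The second parameter is detected by the second Chern character:
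$$\eta=\sum_i\zeta_i\,{\rm ch}_2(V_i)\cdot D=\tfrac12(\zeta_{-1}+\zeta_1).$$
In these coordinates the stability region is $|\eta|<t/2$. For general $k$ it is $|\eta+kt|<t/2$.

At fixed $t$ these intervals tile the $\eta$-line. Twisting by $\mathcal O(D)$ sends $k$ to $k-3$ and leaves $\zeta$ unchanged. So the parameters with Kähler class $t$ form a circle of length $3t$, and $3t$ is exactly $Q(\omega)$.

This suggests choosing $\omega$ and $\eta$ first and letting them determine the bundle. We now show that this can always be done.

## 4. D-brane Resolutions

**Theorem.** *There are $|W|$ continuous piecewise linear maps $\zeta^\sigma:\mathcal K\times\mathbb R^g\to\Theta$, given by (5.2) below, such that $\kappa(\zeta^\sigma(\omega,\eta))=\omega$. Together they induce a homeomorphism*
$$\coprod_\sigma\ \frac{\mathcal K\times\mathbb R^g}{\eta\sim\eta+Q(\omega)\mathbb Z^g}\ \xrightarrow{\ \sim\ }\ \kappa^{-1}(\mathcal K).\tag{4.1}$$
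*Every projective crepant resolution of $X$ is $\mathcal V_\zeta$ for some generic $\zeta$. For every $\omega\in\mathcal K$, the set $\kappa^{-1}(\omega)$ consists of $|W|$ disjoint copies of the torus $\mathbb R^g/Q(\omega)\mathbb Z^g$.*

The open set $\kappa^{-1}(\mathcal K)$ contains all generic parameters.

The index $\sigma$ runs over *sectors*. Two chambers belong to the same sector if their bundles $P|_U$ agree up to a twist by an exceptional divisor. We count the sectors in section 5.

Fix a sector, and the bundle $P$ of one chamber in it. Call its restriction $P_U$. Now let $Y$ be *any* projective crepant resolution. Transporting the chosen bundle through the isomorphism in codimension one gives a $\Lambda$-invariant reflexive sheaf $P^0$ on $Y$ extending $P_U$. Fix also $\omega\in\operatorname{Nef}(Y)\cap\mathcal K$ and $\eta\in\mathbb R^g$.

**Step 1: a torsion pair.** Let ${\rm Coh}_Z$ be the category of coherent sheaves supported on $Z$. For $G\in{\rm Coh}_Z$, let $r_a(G)$ be its length at the generic point of $D_a$, and put $r=\sum r_a$. Define the additive function
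$$\xi(G)=\omega\cdot{\rm ch}_2(G)+\sum_a\eta_a\,r_a(G).\tag{4.2}$$
It vanishes on points. If $r(G)=0$, it is the area of the curve cycle of $G$, and so is nonnegative. For any divisor $E$,
$$\xi(G(E))=\xi(G)+\sum_ar_a(G)\ \omega\cdot E\cdot D_a.\tag{4.3}$$

Define two subcategories of ${\rm Coh}_Z$:

- $\mathcal T$ consists of the sheaves all of whose quotients with $r>0$ have $\xi>0$.
- $\mathcal F$ consists of the sheaves all of whose nonzero subsheaves have $r>0$ and $\xi\le0$.

These form a torsion pair. Indeed, $\mathcal T$ is closed under quotients and extensions in a noetherian category, and clearly $\mathcal F\subset\mathcal T^\perp$. Conversely, let $G\in\mathcal T^\perp$. It has no nonzero subsheaf with $r=0$. If it had a subsheaf with $\xi>0$, one of least $r$ would lie in $\mathcal T$. Hence $G\in\mathcal F$.

**Step 2: the extension.** Let $\widehat P$ be the direct image of $P_U$ on $Y$. With $A$ as in (2.3), reflexivity gives $\widehat P=\bigcup_kP^0(kA)$. Call a coherent extension $P\subset\widehat P$ of $P_U$ *adapted* if
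$$\operatorname{Hom}(P,\mathcal F)=0,\qquad\text{and every coherent subsheaf of }\widehat P/P\text{ lies in }\mathcal F.\tag{4.4}$$
We show that there is exactly one adapted extension.

The sheaf $G=P^0/P^0(-A)$ is pure of dimension two, or zero. It has a finite filtration whose factors $G_l$ either have $r=0$ or are torsion free of rank one on some $D_a$. Therefore $\xi$ is bounded on the subsheaves of $G$ by $\sum_l\max(0,\xi(G_l))$. By (2.3) and (4.3), there is an $N$ such that
$$G(kA)\in\mathcal F,\qquad G(-kA)\in\mathcal T\qquad\text{for all }k\ge N.$$
The same $A$ and $N$ work for all nearby $(\omega,\eta)$ with $\omega$ nef.

Define $P$ by requiring that
$$P^0(-NA)\subset P\subset P^0(NA),\tag{4.5}$$
and that $P/P^0(-NA)$ be the $\mathcal T$-part of $P^0(NA)/P^0(-NA)$. Then $P^0(kA)/P\in\mathcal F$ and $P/P^0(-kA)\in\mathcal T$ for all $k\ge N$. A sheaf in $\mathcal F$ is supported on $\bigcup D_a$, so any map to it from $P$ factors through some $P/P^0(-kA)$ and vanishes. Thus $P$ is adapted. It is reflexive, since $P^0(NA)/P$ has no subsheaf of dimension below two.

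If $P$ and $P'$ are both adapted, then $\operatorname{Hom}(P,\widehat P/P')=0$. So every endomorphism of $P_U$ carries $P$ into $P'$. This proves uniqueness, and it also gives
$$\operatorname{End}(P)=\operatorname{End}(P_U)=\Lambda .$$
In particular $P=\bigoplus P_i$, with $P_i=e_iP$.

**Step 3: $P$ gives a derived equivalence.** Since $\pi$ is crepant, Grothendieck duality reads
$$\operatorname{RHom}(G,F)=\operatorname{RHom}_R(\operatorname{RHom}(F,G),R).\tag{4.6}$$
By local duality on $R$, the Matlis dual of $\operatorname{Ext}^{3-k}(P,F)$ is then the group with supports $\operatorname{Ext}^k_Z(F,P)$. The first two local cohomology sheaves of $P$ are $\mathcal H^0_Z(P)=0$ and $\mathcal H^1_Z(P)=\widehat P/P$. So for every coherent sheaf $F$,
$$\operatorname{Ext}^{\ge3}(P,F)=0,\qquad \operatorname{Ext}^2(P,F)^\vee=\operatorname{Ext}^1_Z(F,P)=\operatorname{Hom}(F,\widehat P/P).\tag{4.7}$$
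By (4.4), the last group vanishes for $F=P$ and for $F\in\mathcal T$.

It follows that $\operatorname{Ext}^2(P,P)=0$, and that restriction to $U$ is injective on $\operatorname{Ext}^1(P,P)$. Applying (A) to the chamber from which $P_U$ came, we find
$$\operatorname{Ext}^1_U(P_U,P_U)=H^1(X\setminus\{o\},\Lambda)=H^2_o(\Lambda)=0,$$
because $\Lambda$ has depth three. Hence $\operatorname{RHom}(P,P)=\Lambda$.

Generation follows by a standard Calabi–Yau argument (compare [26,29]). Since $\Lambda$ has finite global dimension, $-\otimes^{L}_\Lambda P$ embeds $D^b(\Lambda)$ in $D^b(Y)$, with right adjoint $\Phi=\operatorname{RHom}(P,-)$. By (4.6), its image and $\ker\Phi$ are orthogonal in both directions, so $D^b(Y)$ is their direct sum.

The indecomposable objects $\mathcal O_Y$ and $\mathcal O_y$, for $y$ a closed point, must all lie in the same summand. The other summand is orthogonal to all points and so is zero. As $P\neq0$, we get $\ker\Phi=0$, and $\Phi$ is an equivalence.

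**Step 4: points are semistable modules.** We work with complexes supported on $Z$. Let $\mathcal A$ be the heart that $\Phi$ identifies with the modules of finite length. Let $\mathcal B$ be the tilted heart, whose objects have $H^{-1}\in\mathcal F$, $H^0\in\mathcal T$, and no other cohomology. Then $\xi\ge0$ on $\mathcal B$.

We use the following fact about hearts of bounded t-structures [30].

**(C)** If the objects of $\mathcal B$ have $\mathcal A$-cohomology only in degrees $0$ and $1$, then $(\mathcal A\cap\mathcal B[1],\ \mathcal A\cap\mathcal B)$ is a torsion pair in $\mathcal A$, and $(\mathcal B\cap\mathcal A,\ \mathcal B\cap\mathcal A[-1])$ is a torsion pair in $\mathcal B$.

The hypothesis holds here. By (4.4) and (4.7), $\Phi(\mathcal T)$ lies in degrees $0,1$, and $\Phi(\mathcal F)$ lies in degrees $1,2$.

Each $\mathcal O_y$ is simple in $\mathcal B$. To see this, note that a subobject is a sheaf $G\in\mathcal T$ with a map to $\mathcal O_y$ whose kernel $G'$ lies in $\mathcal F$. If $G'\neq0$, then $r(G)>0$ and $\xi(G)=\xi(G')\le0$, which is impossible. So $G$ is $0$ or $\mathcal O_y$.

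By (C), $\mathcal O_y$ lies either in $\mathcal A$ or in $\mathcal A[-1]$. As $\operatorname{Hom}(P,\mathcal O_y)\ne0$, it lies in $\mathcal A$. Thus $\operatorname{Ext}^1(P,\mathcal O_y)=0$ for every $y$, and *$P$ is locally free*. The module $\Phi(\mathcal O_y)$ is the fibre of $V=P^\vee$ at $y$, and it has dimension vector $d$.

Define the FI parameters by
$$\zeta_j=\zeta^\sigma_j(\omega,\eta)=\xi(s_j\otimes^L_\Lambda P).\tag{4.8}$$
Then $\xi=\zeta\cdot\dim\Phi$, and in particular $\zeta\cdot d=0$. By (C), $\mathcal A\cap\mathcal B$ is closed under subobjects in $\mathcal A$. Every submodule of $\Phi(\mathcal O_y)$ therefore comes from $\mathcal B$ and has $\xi\ge0$. So every fibre of $V$ is $\zeta$-semistable.

For any $\zeta'\in\Theta$, Riemann–Roch shows that the function $\zeta'\cdot\dim\Phi$ has the form (4.2), with parameters
$$\Xi_P(\zeta')=\Big(\sum_i\zeta'_i\,c_1(V_i),\ \ \sum_i\zeta'_i\,{\rm ch}_2(V_i)\cdot D_a\Big)\in N^1\times\mathbb R^g.\tag{4.9}$$
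Conversely, every additive function that vanishes on points is $\zeta'\cdot\dim\Phi$ for a unique $\zeta'$. Also $\xi$ determines $(\omega,\eta)$, through its values on curves and on the $\mathcal O_{D_a}$. Hence $\Xi_P$ is a linear isomorphism, and $\Xi_P(\zeta)=(\omega,\eta)$.

Call $(\omega,\eta)$ *very general* if $\xi$ vanishes on no class in $K_0({\rm Coh}_Z)\cong\mathbb Z^n$ other than the multiples of a point. This excludes countably many hyperplanes, and it makes $\zeta$ very general.

Whenever $\zeta$ is generic, the family $V$ defines a morphism $Y\to\mathcal V_\zeta$ over $X$. Both spaces are crepant resolutions, so its Jacobian vanishes nowhere. Being proper and birational, it is an isomorphism. Therefore
$$\mathcal V_\zeta\cong Y,\qquad\kappa(\zeta)=\omega.\tag{4.10}$$
Every projective crepant resolution is thus a phase of the gauge theory.

**Step 5: every very general $\zeta$ arises in this way.** Start now from a very general $\zeta$ in our sector. Put $Y=\mathcal V_\zeta$, and twist the dual universal bundle $P$ so that it extends $P_U$. Put $(\omega,\eta)=\Xi_P(\zeta)$, so that $\omega$ is ample and $\xi=\zeta\cdot\dim\Phi$. It suffices to show that $P$ is adapted.

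For $S\in\mathcal A$, Serre duality shows that $\operatorname{Ext}^k(S,\mathcal O_y)$ vanishes outside $0\le k\le3$. So a minimal free resolution of $S$ at $y$ lies in degrees $-3,\dots,0$. Its leftmost map is injective, because the cohomology is torsion. There are two consequences:

- If $\operatorname{Hom}(S,\mathcal O_y)=0$ for all $y$, the cohomology sheaves of $S$ lie in degrees $-2,-1$.
- If $\operatorname{Hom}(\mathcal O_y,S)=0$ for all $y$, they lie in degrees $-1,0$.

Every object of $\mathcal A$ is filtered by objects that are stable for the slope $-\xi/\text{length}$, and the $\mathcal O_y$ are stable of slope zero. A stable $S$ with $\xi<0$ falls under the first case. A stable $S$ with $\xi\ge0$ is either a point or falls under the second.

Let $\mathcal B'$ be the tilt of $\mathcal A$ generated by the stable $S$ with $\xi(S)\ge0$ and by the shifts $S[-1]$ of those with $\xi(S)<0$. Its objects have cohomology sheaves in degrees $-1,0$, and $\xi\ge0$ on it. By (C), applied to ${\rm Coh}_Z[1]$ and $\mathcal B'$, it is the tilt of ${\rm Coh}_Z$ at a torsion pair $(\mathcal T',\mathcal F')$. We have $\xi\ge0$ on $\mathcal T'$ and $\xi\le0$ on $\mathcal F'$.

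Since $\zeta$ is very general, $\xi\ne0$ whenever $r>0$. This gives $\mathcal T'\subset\mathcal T$. Points lie in $\mathcal T'$ and curves have $\xi>0$, which gives $\mathcal F'\subset\mathcal F$. The two torsion pairs therefore coincide, and $\mathcal B'=\mathcal B$.

By construction $\Phi(\mathcal B')$ lies in degrees $0,1$. Hence $\operatorname{Hom}(P,\mathcal F)=0$ and $\operatorname{Ext}^2(P,\mathcal T)=0$. In view of (4.7), these are the conditions (4.4).

## 5. D-brane Flops

**A closed formula.** For a reflexive extension $P'$ of $e_iP_U$, set
$$\xi(P'-P^0_i)=\xi(P'/P'')-\xi(P_i^0/P''),$$
where $P''$ is any extension contained in both. Define
$$\tau_i(\omega,\eta)=\max_{P'}\ \xi(P'-P_i^0).\tag{5.1}$$
The maximum is attained at the adapted extension $P_i$. Indeed, by (4.4) we have $P'/(P'\cap P_i)\in\mathcal F$ and $P_i/(P'\cap P_i)\in\mathcal T$.

Let $\chi_{ji}=\sum_k(-1)^k\dim\operatorname{Ext}^k(s_j,s_i)$, the antisymmetrized adjacency matrix of the quiver. If $\Lambda$ acts on $G\in{\rm Coh}_Z$, the minimal projective resolution of $s_j$ gives
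$$[s_j\otimes^L_\Lambda G]=\sum_i\chi_{ji}\,[e_iG].$$
Apply this to $P/P^0(-NA)$ and to $P^0/P^0(-NA)$, and subtract. Then (4.8) becomes
$$\boxed{\ \zeta^\sigma_j(\omega,\eta)=\xi(s_j\otimes^L_\Lambda P^0)+\sum_i\chi_{ji}\,\tau_i(\omega,\eta)\ }\tag{5.2}$$
On each nef cone the first term is linear in $(\omega,\eta)$.

**Piecewise linearity.** Work near a point of $(\operatorname{Nef}(Y)\cap\mathcal K)\times\mathbb R^g$. At very general points, $P$ is the dual universal bundle of one of finitely many chambers. For each chamber it is fixed up to a twist by compact divisors, and (4.5) bounds the twist. So only finitely many $P$ occur at these points.

The maximum of the corresponding finitely many linear functions is at most $\tau_i$, with equality on a dense set. But $\tau_i$ is a supremum of linear functions, so it is lower semicontinuous. Equality therefore holds throughout the neighbourhood.

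Thus $\zeta^\sigma$ is continuous and has locally finitely many linear pieces. Each piece is one of the isomorphisms $\Xi_P^{-1}$.

**Crossing a flop.** Suppose that $\omega\in\mathcal K$ is nef on both $Y$ and $Y'$. Reflexive extensions on the two spaces correspond bijectively. The numbers $r_a$ are computed at generic points of divisors. The number $\omega\cdot{\rm ch}_2$ is computed on the surfaces $H$ of section 2, which avoid the flopped curves.

Every term of (5.2) therefore has the same value on $Y$ and on $Y'$. So $\zeta^\sigma$ is well defined and continuous on all of $\mathcal K\times\mathbb R^g$. By (4.10) and continuity, $\kappa(\zeta^\sigma(\omega,\eta))=\omega$ everywhere.

**The periods.** Let $D=\sum m_aD_a$, with $m\in\mathbb Z^g$. By (4.3), replacing $\eta$ by $\eta+Q(\omega)m$ replaces $\xi(G)$ by $\xi(G(-D))$. It therefore replaces $P$ by $P(D)$ and leaves (4.8) unchanged. Hence the map (4.1) is well defined.

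A generic $\zeta$ has at most one preimage under (4.1). By (4.10), any two preimages give the same $Y$ and the same universal bundle up to a twist. They therefore lie in the same sector, and the twist is by a compact divisor. So their values of $\eta$ differ by an element of $Q(\omega)\mathbb Z^g$.

**The map (4.1) is a homeomorphism.** Near any point, after translating to the origin, $\zeta^\sigma$ agrees with a map $f$ that is linear and invertible on each maximal cone of a finite complete fan. Two cones sharing a facet are sent to opposite sides of its image, since otherwise some generic $\zeta$ would have two preimages. So $f$ is a local homeomorphism away from the cones of codimension two.

Let $\Delta$ be the image of those cones. The set $\operatorname{im}f\setminus\Delta$ is open and closed in the connected set $\Theta\setminus\Delta$. Since $\operatorname{im}f$ is closed, $f$ is onto. As $f$ is homogeneous and $f^{-1}(0)=0$, it maps neighbourhoods of the origin onto neighbourhoods of the origin. Hence (4.1) is open.

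If two distinct points had the same image, disjoint neighbourhoods of them would have overlapping open images. The overlap would contain a generic $\zeta$ with two preimages. So (4.1) is injective.

The source of (4.1) is a finite union of torus bundles over $\mathcal K$, so its image is closed in $\kappa^{-1}(\mathcal K)$. By Step 5 the image is dense. So (4.1) is surjective.

**Counting the sectors.** Let $p$ be a curve of singularities. The completed strict henselization of $R_p$ is $k[[u,v]]^{\Gamma}$, with $k$ algebraically closed and $\Gamma\subset SL_2(k)$ finite.

Over this ring $\Lambda$ has global dimension two. So $\operatorname{Hom}(M,L)$ is projective for every reflexive $L$, and every indecomposable reflexive module $L_\rho$ is a summand of $M$. Thus $\Lambda$ becomes Morita equivalent to the orbifold algebra $k[[u,v]]\rtimes\Gamma$.

Write $M_i=\bigoplus_\rho L_\rho^{m_{i\rho}}$ over this ring. The induced FI parameters are $\bar\zeta_\rho=\sum_i\zeta_im_{i\rho}$. They lie in the monodromy-invariant part $\mathfrak h_p^{\rm mon}$ of the real Cartan space. For generic $\zeta$ they avoid the root hyperplanes, because a positive root determines a dimension vector $0<d'<d$.

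For an ADE orbifold, two such parameters have the same stable modules exactly when they lie in the same Weyl chamber [31]. Having the same stable modules is equivalent to having the same universal bundle over $\operatorname{Spec}R_p$, up to a twist. Moreover $P_U$ is determined by these restrictions. So two generic parameters lie in the same sector exactly when they determine the same Weyl chamber for every $p$.

The linear map $\Theta\to\bigoplus_p\mathfrak h_p^{\rm mon}$ is onto. To see this, fix a bundle $P$ and take the degrees of $\sum\zeta_ic_1(V_i)$ on the exceptional curves over each $p$. These degrees are linear functions of $\bar\zeta$. They take all monodromy-invariant values, because $\Xi_P$ is onto and the noncompact exceptional divisors pair with these curves through the invertible Cartan matrices. So the map has rank at least $\sum_p\dim\mathfrak h_p^{\rm mon}$.

Finally, a Weyl chamber meets $\mathfrak h_p^{\rm mon}$ exactly when the monodromy preserves it. The fundamental chamber is preserved, so such chambers are indexed by $W_p^{\rm mon}$. There are therefore $|W|$ sectors, and the theorem is proved. ∎

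We note three consequences.

**Any sequence of flops can be performed, from any generic starting parameters.** A path $\omega(s)$ in $\mathcal K$ lifts to the path $\zeta^\sigma(\omega(s),\eta)$. We may choose $\sigma$ and $\eta$ so that it begins at any given point of $\kappa^{-1}(\omega(0))$. The tori do not degenerate when a curve flops, because $Q$ remains positive definite.

**Intersection numbers give the size of each phase.** Normalize $d\zeta$ by the lattice $\Theta\cap\mathbb Z^n$, and $d\omega$ by the lattice of classes with integer degree on all curves. The map $\Xi_P$ takes the first lattice onto the set of $(\omega,\eta)$ for which $\xi$ is integer valued. This condition says that $\omega$ is integral and that $\eta_a+\omega\cdot{\rm ch}_2(\mathcal O_{D_a})\in\mathbb Z$. So $\Xi_P$ has unit Jacobian, and
$$\kappa_*(d\zeta)=|W|\ \det\big(-\omega\cdot D_a\cdot D_b\big)\ d\omega .\tag{5.3}$$

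**For an abelian gauge group the formula is elementary.** If $d_i=1$, the reflexive extensions are the line bundles $P_i^0(\sum m_aD_a)$. Then (5.1) is a tropical theta function:
$$\tau_i=\max_{m\in\mathbb Z^g}\Big[\sum_am_a\big(\eta_a+\omega\cdot c_1(P^0_i)\cdot D_a\big)-\tfrac12\,m^TQ(\omega)\,m\Big].\tag{5.4}$$
This is the case that parallels [17,20]. For $\mathbb C^3/\mathbb Z_3$, with $P_1^0=\mathcal O(1)$, the maximum passes from $m=0$ to $m=1$ at $\eta=t/2$, in agreement with section 3.

We can now return to the original examples. The orbifold $\mathbb C^3/(\mathbb Z_2\times\mathbb Z_2)$ has three lines of $A_1$ singularities and no compact divisor. Each Kähler class of each of its four resolutions therefore comes from exactly eight values of $\zeta$. The sectors are the eight choices of sign for the combinations $\zeta_1+\zeta_2$, $\zeta_1+\zeta_3$ and $\zeta_2+\zeta_3$ that appear in [5].

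For an isolated $\mathbb C^3/\mathbb Z_{11}$ singularity, each Kähler class comes from a single five-torus in $\Theta=\mathbb R^{10}$. For the anticanonical cone over any del Pezzo surface, and any of its quivers, each Kähler class of each flopped phase comes from a single circle.

## 6. Conclusions

A single quiver gauge theory contains every projective geometric phase of its singularity. Its FI parameters consist of a Kähler class, a choice of Weyl chamber along each singular curve, and one angle for each compact divisor. The angles are measured by the second Chern characters of the tautological bundles.

The theorem concerns the classical vacuum moduli space, and it assumes that a noncommutative crepant resolution is given. It says nothing about nonprojective resolutions, and it does not describe how the tori degenerate or join at the boundary of $\mathcal K$, where divisors collapse.

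Greene [5] asked for the relation between the gauge theory parameters and the complexified parameters of the sigma model. If we write $\eta=Q(\omega)b$ and $B=\sum b_aD_a$, then (4.2) becomes $\omega\cdot({\rm ch}_2-B\,{\rm ch}_1)$, and the periods become integral shifts of $B$. The angles thus enter formally as a compactly supported $B$-field. Whether they are related to the $B$-field of the conformal field theory remains open.
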